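\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\dfn#1{{\em #1}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\E{\mathcal{E}}
\DeclareMathOperator\tb{tb}
\DeclareMathOperator\rot{r}
\DeclareMathOperator\Int{int}
\DeclareMathOperator\sign{sign}
\def\tbb{\overline{\tb}}

\begin{document}

\title{The contact widths of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contact widths of knots in the standard contact $3$--sphere are exactly the rational numbers, and that the width of a non-trivial knot is always attained by a solid torus. This settles a conjecture of Etnyre, Li and Tosun: one of its three assertions is true and the other two are false. The main tool is a structure theorem for the slopes of non-thickenable solid tori that holds in every non-trivial knot type. As an application we compute the maximal Thurston-Bennequin invariant of every cable of a non-trivial knot in terms of the width of that knot.
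\end{abstract}

\maketitle

\section{Introduction}

The Legendrian and transverse cables of a knot type $K$ in $(S^3,\xi_{std})$ are governed by the solid tori representing $K$. This was discovered by Etnyre and Honda \cite{EH05}, who introduced the \dfn{contact width} $\omega(K)$, the supremum of the dividing slopes of these solid tori. It satisfies
\[
\tbb(K)\leq\omega(K)\leq\tbb(K)+1,
\]
where $\tbb$ is the maximal Thurston-Bennequin invariant. Chakraborty, Etnyre and Min \cite{CEM} classified the cables of slope greater than $\lceil\omega(K)\rceil$ and, under a thickening hypothesis, reduced the other slopes to questions about solid tori. However, the solid tori themselves have been understood only in special families, such as torus knots and their cables \cite{EH05,ELaT,LaF}. To our knowledge every width computed so far is an integer, and no further restriction on the width of a general knot was known.

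The unknot has $\tbb=-1$ and $\omega=0$. The first other knots with $\omega>\tbb$ came from the ``Legendrian large'' cables of Yasui \cite{Yasui,McC,CEM}. Etnyre, Li and Tosun \cite{ELiT} then showed that a knot with such cables is Lagrangian slice, and that $\omega=\tbb$ for $L$-space knots with $\tbb=2g-1$ and for many cables. They proposed a picture of the width in general \cite[Conjecture~1.5]{ELiT}, which makes three assertions about a non-trivial knot $K$:
\begin{enumerate}
\item[(a)] if $K$ is not Lagrangian slice, then $\omega(K)=\tbb(K)$;
\item[(b)] if $K$ is Lagrangian slice, then $\omega(K)>\tbb(K)$;
\item[(c)] $\omega(K)<\tbb(K)+1$.
\end{enumerate}
Here we determine all possible values of the width. In doing so we prove (c) and disprove (a) and (b).

\smallskip
\noindent
{\bf Conventions.} A curve in the class $p\lambda+q\mu$, where $\lambda$ is the Seifert longitude and $\mu$ the meridian, has slope $q/p$, and its knot type is the cable $K_{(p,q)}$. Slopes increase clockwise around the Farey graph. We write $|s\bullet s'|$ for the geometric intersection number of two slopes. The \dfn{slope} of a solid torus with convex boundary is its dividing slope. We say $N$ \dfn{thickens} to $N'$ if $N'$ is the union of $N$ and a collar, and $N$ is \dfn{non-thickenable} if all its thickenings have the same slope as $N$.

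\subsection{The values of the width}

\begin{theorem}\label{attained}
If $K$ is a non-trivial knot type in $(S^3,\xi_{std})$, then some solid torus representing $K$ has slope $\omega(K)$. In particular $\omega(K)$ is rational and
\[
\tbb(K)=\lfloor\omega(K)\rfloor .
\]
The unknot is therefore the only knot with $\omega=\tbb+1$.
\end{theorem}

Rationality is the only restriction.

\begin{theorem}\label{realize}
Every rational number is the contact width of a non-trivial knot. The contact widths of non-trivial Lagrangian slice knots are exactly the rational numbers in $[-1,0)$.
\end{theorem}

\begin{remark}
Any non-integer width outside $[-1,0)$ contradicts (a), and a Lagrangian slice knot of width $-1$ contradicts (b). A knot of non-integer width has a non-thickenable solid torus of slope greater than $\tbb$, so we also answer \cite[Question~1.13]{ELiT}. Finally, \cite[Section~1.4]{CEM} contains a classification theorem for cables that applies only to knots of non-integer width, and we now know such knots exist.
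\end{remark}

\subsection{Thickening solid tori}
The right handed trefoil has non-thickenable solid tori of slopes $1,\frac12,\frac13,\ldots$, and every other solid torus thickens to one of these slopes \cite{EH05,ELaT}. We show that every non-trivial knot behaves similarly, with finitely many such sequences in place of one.

Let $M$ be a compact connected oriented $3$--manifold whose boundary is a torus. We use the same slope conventions on $\partial M$ as for a knot exterior. A \dfn{descending sequence} is the sequence of slopes of the classes $k\mathbf r+\mathbf v$, $k=0,1,2,\ldots$, where $\mathbf r,\mathbf v\in H_1(\partial M)$ are independent and the slopes approach that of $\mathbf r$ from the clockwise side. So they eventually decrease, either to a rational number or to $-\infty$.

\begin{theorem}\label{thicken}
Suppose the torus $\partial M$ is incompressible. There is a set of slopes $\E(M)$, the union of a finite set and finitely many descending sequences, such that every tight contact structure on $M$ contains a convex torus parallel to $\partial M$ with dividing slope in $\E(M)$.
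\end{theorem}

When $M$ is the exterior of a knot $K$ we write $\E(K)$.

\begin{corollary}\label{knotcor}
Let $K$ be a non-trivial knot type in $(S^3,\xi_{std})$.
\begin{enumerate}
\item Every solid torus representing $K$ thickens to a non-thickenable one, and every non-thickenable one has slope in $\E(K)$.
\item If $s\notin\E(K)$, every solid torus of slope $s$ representing $K$ thickens to one with two dividing curves of slope $s$.
\end{enumerate}
\end{corollary}

Item (2) says that $K$ is $s$-minimally thickenable, which is the hypothesis of the classification of negative cables in \cite[Section~1.4]{CEM}. That classification thus applies to every non-trivial knot, at all slopes below $\omega(K)$ that are not in $\E(K)$. Theorem~\ref{thicken} also bounds the twisting of Legendrian knots with no assumption on their homology class.

\begin{corollary}\label{framing}
Let $K$ be a knot in a closed connected oriented $3$--manifold $Y$, whose exterior has incompressible boundary. The contact framings of $K$, over all tight contact structures on $Y$ for which $K$ is Legendrian, are bounded above.
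\end{corollary}

The proof of Theorem~\ref{thicken} starts from the method of Colin, Giroux and Honda \cite{CGH}, who put a tight contact structure in minimal position with respect to a triangulation. In their work the structure is fixed along the boundary. We let the boundary torus move, and show that its dividing set is close to the boundary of a normal surface. A theorem of Jaco and Sedgwick \cite{JS}, extending one of Hatcher \cite{Hatcher}, then gives finitely many limit slopes. An Euler characteristic count tells us from which side they are approached.

\subsection{Maximal Thurston-Bennequin invariants of cables}
Combining these results with those of \cite{CEM,ELiT} on Legendrian large cables, that is, Legendrian $(p,q)$-cables with $\tb>pq$, we obtain a formula at every cabling slope.

\begin{theorem}\label{cables}
Let $K$ be a non-trivial knot and $p\geq2$.
\begin{enumerate}
\item If $q/p>\omega(K)$, then
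\[
\tbb(K_{(p,q)})=pq-\min\{|s\bullet q/p| : s\in\Q,\ s\leq\omega(K)\}.
\]
\item If $q/p\leq\omega(K)$, then $\tbb(K_{(p,q)})=pq$ unless $K$ is smoothly slice and $q=-1$. In that case
\[
\tbb(K_{(p,-1)})=\min\{-1,\ \lfloor-1/\omega(K)\rfloor-2p\}.
\]
\end{enumerate}
\end{theorem}

In particular, $K$ has Legendrian large cables if and only if it is smoothly slice and $\omega(K)\geq-1/3$. By \cite{ELiT}, a smoothly slice knot of width at least $-1/3$ is then Lagrangian slice.

The knots of non-integer width that we construct are satellites, which leaves the following open.

\begin{question}
Which rational numbers are contact widths of hyperbolic knots?
\end{question}

\smallskip
\noindent
{\bf Organization:} Section~\ref{background} collects the results we use. Theorems~\ref{thicken} and~\ref{attained} and the two corollaries are proved in Section~\ref{thicksec}, Theorem~\ref{realize} in Section~\ref{realsec}, and Theorem~\ref{cables} in Section~\ref{cablesec}.

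\section{Background}\label{background}

We freely use convex surface theory as developed in \cite{Giroux,Honda00}, including Legendrian realization, edge rounding, bypass attachment and Giroux's criterion for tightness. Since a tight contact structure on $S^3$ is isotopic to $\xi_{std}$ \cite{Eli}, we often fix a smooth configuration in $S^3$ and vary the tight contact structure instead.

\subsection{Solid tori}\label{tori}
We need the following parts of the classification in \cite{Honda00}.
\begin{enumerate}
\item In a tight solid torus of slope $s$, the convex tori parallel to the boundary have exactly the rational slopes $s'\leq s$, and each occurs with two dividing curves.
\item Given the boundary foliation, there is one tight structure on a solid torus with two longitudinal dividing curves. It is a standard neighborhood of a Legendrian knot.
\item A tight solid torus with two dividing curves of slope $-1/2$ is universally tight.
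\item If $s<s'<0$, a universally tight solid torus with two dividing curves of slope $s$ embeds in the region $\{\rho^2<-1/s'\}$ of $(S^1\times\R^2,\ker(d\phi+\rho^2d\theta))$, as a tubular neighborhood of the core and preserving longitudes.
\end{enumerate}
A knot type is \dfn{uniformly thick} if each solid torus representing it thickens to a standard neighborhood of a Legendrian representative with $\tb=\tbb$. Then $\omega=\tbb$, and the knot is non-trivial.

\begin{lemma}\label{utp}
For every integer $n$ there is a uniformly thick knot with $\tbb=n$.
\end{lemma}
\begin{proof}
For odd $k\geq3$ the $(2,-k)$-torus knot is Legendrian simple and uniformly thick, with $\tbb=-2k$ \cite{EH01,EH05}. By \cite[Theorem~1.1]{LaF}, cables of a knot with these two properties again have them. For odd $q>-4k$ the $(2,q)$-cable has $\tbb=q-4k$ \cite{EH05}, which gives all odd $n$. Connected sums of uniformly thick knots are uniformly thick \cite[Theorem~1.4]{EH05}, and summing with the left handed trefoil lowers $\tbb$ by $5$ \cite{EH03}. This gives all even $n$.
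\end{proof}

\subsection{Trivial bypasses}\label{trivial}
Consider a Legendrian arc on a convex surface that meets the dividing set in its endpoints and in one interior point. Suppose two consecutive ones of these three points are the corners of a bigon between the arc and the dividing set, and the third is not on the bigon. There are two such configurations, and they are mirror images. For a given side of the surface exactly one of them is \dfn{trivial}, meaning that a bypass attached along it from that side does not change the dividing set. Honda's Right-to-Life principle \cite{Honda02} says that a bypass along a trivial arc exists in every collar on that side.

\subsection{Normal surfaces}
A normal surface in a triangulated $3$--manifold is determined by the number of triangles and quadrilaterals of each type that it has in each tetrahedron. A non-negative integer vector comes from an embedded normal surface exactly when it has at most one quadrilateral type per tetrahedron and satisfies the linear \dfn{matching equations}. These say that the numbers of normal arcs of each type agree on the two sides of each interior triangle.

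\begin{theorem}[Jaco and Sedgwick {\cite[Section~3]{JS}}]\label{js}
A compact connected orientable $3$--manifold $X$ with torus boundary has a triangulation with exactly one vertex on $\partial X$. In such a triangulation, inessential normal curves on $\partial X$ are vertex links, isotopic normal curves on $\partial X$ are normally isotopic, and only finitely many slopes occur on the boundaries of embedded normal surfaces.
\end{theorem}

\subsection{Band sums and Lagrangian disks}\label{bands}
Two Legendrian curves joined by a Legendrian arc have a \dfn{Legendrian band sum} along the arc, also called an ambient surgery \cite{DR}. The band is given by the contact framing of the arc, and the sum is obtained from the summands by an exact Lagrangian saddle cobordism. The contact framing of the sum is one more than the framing inherited from the summands.

We normalize the HOMFLY polynomial by $v^{-1}P_+-vP_-=zP_0$, with value $1$ on the unknot. The Morton--Franks--Williams inequality gives \cite{FT}
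\begin{equation}\label{mfw}
\tbb(K)\leq\min\deg_vP(K)-1.
\end{equation}

A knot type is \dfn{Lagrangian slice} if a Legendrian representative bounds a Lagrangian disk in $(B^4,\omega_{std})$. Then $\tbb=-1$ \cite{Chantraine}.

\begin{theorem}[Conway, Etnyre and Tosun \cite{CET}]\label{cet}
Removing a neighborhood of a Lagrangian disk from a strong symplectic filling gives a strong filling of contact $(+1)$-surgery on the boundary of the disk. A Legendrian knot in $(S^3,\xi_{std})$ bounds a Lagrangian disk in $B^4$ if and only if contact $(+1)$-surgery on it is strongly fillable.
\end{theorem}

\section{Thickening solid tori}\label{thicksec}

This section proves Theorem~\ref{thicken} and its consequences. Let $X\subset\Int M$ be the complement of an open collar of $\partial M$, triangulated as in Theorem~\ref{js}. The word ``bounded'' and the symbol $O(1)$ always refer to bounds that do not depend on the contact structure.

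\subsection{Minimal position}
Let $W$ be a regular neighborhood in $M$ of the $1$--skeleton, made of a ball for each vertex and a $1$--handle for each edge. Its boundary $\Sigma$ is the union of a part $\Sigma_0$ lying on the balls and an annulus $A_e$ for each edge $e$. Each triangle, including the two in $\partial X$, meets $M\setminus\Int W$ in a disk that we call a \dfn{face}. Let $\beta\subset\Sigma$ be the union of the boundaries of the faces. The boundary of a face crosses the annuli in three arcs, its \dfn{sides}. The sides cut the annuli into rectangles, which we call \dfn{strips}.

On the boundary of each ball fix a simple closed curve that meets every attaching disk of a $1$--handle in one arc. Let $\Gamma_0$ be the part of these curves in $\Sigma_0$. We choose them so that $\Gamma_0$ is transverse to $\beta$ and meets every component of $\beta$.

Now let $\xi$ be a tight contact structure on $M$. After an isotopy of $\xi$ supported in $\Int M$, the surface $\Sigma$ is convex, with a dividing set $\Gamma$ that is transverse to $\beta$ and satisfies $\Gamma\cap\Sigma_0=\Gamma_0$. Indeed, we can make the balls Darboux balls divided by the chosen curves, and the $1$--handles standard neighborhoods of Legendrian arcs ending on those curves. Among all isotopic copies of $\xi$ and dividing sets $\Gamma$ with these properties, choose one that minimizes $|\Gamma\cap\beta|$. We put no condition on $\Gamma\cap A_e$.

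An arc of $\Gamma$ that crosses a strip from one side to the other will be called a \dfn{rung}.

\begin{lemma}\label{rungs}
All but at most four components of $\Gamma$ in a strip are rungs, and the others end on $\partial\Sigma_0$. There is no bypass for $\Sigma$ outside $W$ along an arc in a strip that crosses three consecutive rungs.
\end{lemma}
\begin{proof}
By tightness a strip contains no closed dividing curve. If an arc had both ends on the same side, we could push an innermost such arc across $\beta$ and lower $|\Gamma\cap\beta|$. Since $\Gamma$ meets $\partial A_e$ in four points, the first claim follows. Attaching a bypass as in the second claim gives a convex surface isotopic to $\Sigma$. Its dividing set is unchanged outside the strip, and inside the strip it has an arc with both ends on the same side. This again contradicts minimality.
\end{proof}

Every component of $\beta$ meets $\Gamma$. So we can Legendrian realize $\beta$, with collars foliated by parallel Legendrian curves, and make each face $F$ convex with dividing set $\Gamma_F$. Let $W^+$ be the union of $W$ and thin invariant neighborhoods of the faces, with corners rounded. Its boundary is convex. It consists of one sphere for each tetrahedron and a torus $T$ parallel to $\partial M$. We will show that $T$ is the torus required by Theorem~\ref{thicken}.

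The dividing set $\gamma$ of $\partial W^+$ is assembled by edge rounding from the pieces of $\Gamma\setminus\beta$ and two copies of each $\Gamma_F$. In each strip choose a Legendrian arc parallel to a side and lying in $\partial W^+$. Call it the \dfn{core}, and \dfn{mark} the points where it crosses the rungs. By Lemma~\ref{rungs} and the Right-to-Life principle:
\begin{itemize}
\item[$(*)$] No subarc of a core through three consecutive marked points is trivial for attachment to $\partial W^+$ from the outside.
\end{itemize}
The next lemma is a version of the holonomy lemma of \cite{CGH}. Recall that $\gamma$ is connected on each sphere.

\begin{lemma}\label{spiral}
Let $p_1,\ldots,p_n$ be the marked points, in order, on the core of a strip in one of the spheres. Up to reversal, their cyclic order along $\gamma$ is
\[
p_1,p_3,p_5,\ldots,p_6,p_4,p_2 .
\]
\end{lemma}
\begin{proof}
Orient $\gamma$ as the boundary of the positive disk $R_+$. For $1<i<n$, the core joins $p_i$ to one neighbor $p^+$ through $R_+$ and to the other neighbor $p^-$ through $R_-$. The chord $p^+p_i$ cuts off a bigon of $R_+$ that misses $p^-$. So the arc $p_{i-1}p_ip_{i+1}$ is in one of the two configurations of Section~\ref{trivial}, and the cyclic orientation of $(p^+,p_i,p^-)$ decides which. By $(*)$ this orientation is independent of $i$. Hence the cyclic orientation of $(p_{i-1},p_i,p_{i+1})$ alternates with $i$.

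Suppose that $p_1,p_3,p_2$ occur in this order. Then $p_4$ lies on the arc from $p_3$ to $p_2$, then $p_5$ lies on the arc from $p_3$ to $p_4$, and so on. The other case is the reverse of this one.
\end{proof}

\subsection{A normal surface close to the dividing set}
The marked points cut $\gamma$ into \dfn{segments}; a component of $\gamma$ without marked points counts as one segment. Call a segment \dfn{normal} if it consists of two parts of rungs joined by one arc of some $\Gamma_F$, and the two rungs meet different sides of $F$. Its \dfn{type} is the corner of the triangle that it cuts off.

\begin{lemma}\label{segments}
The following hold.
\begin{enumerate}
\item All but boundedly many segments are normal.
\item The two copies of a face have the same number of normal segments of each type, up to a bounded error.
\item With boundedly many exceptions, two segments leaving adjacent marked points in the same direction are normal of the same type and arrive at adjacent marked points.
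\end{enumerate}
\end{lemma}
\begin{proof}
A piece of $\Gamma\setminus\beta$ that is not a rung contains a piece of $\Gamma_0\setminus\beta$, so boundedly many segments contain such a piece. Any other non-normal segment returns to the strip it left, and so joins points $p_i,p_j$ with $i-j$ odd. On a sphere, Lemma~\ref{spiral} allows at most two of these per strip. This proves (1) on the spheres.

All but boundedly many endpoints of $\Gamma_F$ lie between two points of $\Gamma$ that are on the same side of $F$ and are ends of rungs in both adjacent strips. So, with boundedly many exceptions, an arc of $\Gamma_F$ gives a normal segment in one copy of $F$ exactly when it gives one of the same type in the other. This proves (2). Every face has a copy on a sphere, so (1) holds on $T$ as well.

Finally, the normal segments of one type in a copy of a face are nested. Only the end of a non-normal segment can separate the ends of two successive ones. This gives (3).
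\end{proof}

\begin{lemma}\label{normal}
There is an embedded two-sided normal surface $S\subset X$, possibly empty or disconnected, whose number of normal arcs of each type differs by $O(1)$ from the number of normal segments of that type.
\end{lemma}
\begin{proof}
Fix one of the spheres and orient $\gamma$ on it. For a marked point $p$, let $f(p)$ be the next marked point along $\gamma$, and let $g(p)$ be the next one on the same strip as $p$. Call $p$ \dfn{good} if the segment from $p$ to $f(p)$ is normal, $g(p)$ is two rungs away from $p$, and $gf(p)=fg(p)$.

We claim that all but boundedly many points are good. By Lemmas~\ref{spiral} and~\ref{segments}, with boundedly many exceptions the first two conditions hold and $f(p)$ and $fg(p)$ are two rungs apart on some strip $A'$. By Lemma~\ref{spiral}, either $gf(p)=fg(p)$ or $gfg(p)=f(p)$. In the second case, all marked points of $A'$ other than $fg(p)$ lie on the arc of $\gamma$ from $p$ to $g(p)$. For different $p$ on one strip these arcs have disjoint interiors, and $A'$ has at least three marked points. So the second case occurs at most once for each ordered pair of strips. This proves the claim.

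The good points therefore form boundedly many runs of consecutive points along $\gamma$. Discard the runs with fewer than $30$ points. The number $\ell$ of segments from $p$ to $g(p)$ is constant along a run, because $gf=fg$ there. The sphere has six strips, so $\ell\leq6$. Thus a run repeats periodically the pattern of a closed normal curve that meets each edge of the tetrahedron at most once. Such a curve bounds a normal triangle or quadrilateral.

Two runs cannot have different quadrilateral types. To see this, close up the first, third and fifth periods of each run by arcs of cores. This gives three simple closed curves for each run, and the interior of each closing arc meets $\gamma$ once. Curves from different runs can meet only if the closing arc of one crosses the period of the other. That accounts for at most six of the nine pairs, so some pair is disjoint. But quadrilaterals of different types separate the four vertices into different pairs, so their boundaries cannot be disjoint.

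Let $x$ be the vector that counts the complete periods of each type in each tetrahedron. It has at most one quadrilateral type per tetrahedron, and its arc counts agree with those of the normal segments up to $O(1)$. Let $\mathsf A$ be the matrix of the matching equations, and let $y=\lfloor x/2\rfloor$ coordinatewise. By Lemma~\ref{segments}(2), $b=\mathsf Ay$ lies in a fixed finite set. For each such $b$, the non-negative integer solutions of $\mathsf Ay=b$ have finitely many coordinatewise minimal elements, by Dickson's lemma. Choose a minimal solution $y_0\leq y$. Then $y-y_0$ defines an embedded normal surface. Its double $2(y-y_0)$ is two-sided and differs from $x$ by $O(1)$.
\end{proof}

\subsection{Holonomy}
Coorient $S$ and extend it slightly past $\partial X$, so that $G=S\cap W^+$ is an oriented ribbon graph. It has a vertex for each point of $S$ on an edge and a band for each normal arc. A component of $\partial G$ either bounds a normal disk or is a copy on $T$ of a component of $\partial S$. We call it \dfn{essential} if it is an essential curve on $T$. By Theorem~\ref{js} the essential components have a common slope $r$ from a fixed finite set, and every component crosses strips a bounded number of times.

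Orient each edge $e$. Number the points of $S\cap e$ by $1,2,\ldots$ in this direction, and do the same for the points of $\Gamma$ on each side in $A_e$. The endpoints of the $\Gamma_F$ interlace the points of $\Gamma$, and we give them half-integer numbers. The \dfn{height} of the point numbered $t$ over the vertex of $G$ numbered $j$ is $\pm(t-j)$, with the sign $+$ when the coorientation of $S$ agrees with the direction of $e$.

A component of $\partial G$, with its boundary orientation, is a cyclic sequence of \dfn{steps}: across a strip, around a rounded corner, or across a copy of a face. If we start on $\gamma$ at a small height and follow $\gamma$ through the same step, the height changes by an amount that we call the \dfn{shift}. We now make this precise.

Seen from outside $W^+$, edge rounding displaces a dividing curve half a unit, always to the same side of its direction of travel. The coorientation of $S$ is also always on the same side of $\partial G$. So every corner has shift $\epsilon/2$, where $\epsilon=\pm1$ is a universal sign.

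For the other steps fix a large constant $D$. Call a vertex or band of $G$ \dfn{regular} if, for each step along it, there are arcs of the dividing set starting at all heights in $[-D,D]$, and they all follow the step and change height by the same amount. By Lemmas~\ref{rungs}, \ref{segments} and~\ref{normal}, all but boundedly many vertices and bands are regular. Moreover, their shifts are bounded independently of $D$. For a strip this is Lemma~\ref{rungs}. For a face it holds because the ends of the $i$th normal segment from a corner, and those of the $i$th normal arc of $S$ from that corner, have the same numbers up to $O(1)$. We assign shift $0$ to the steps along irregular vertices and bands. The two steps along any band then have opposite shifts.

For a component $c$ of $\partial G$, let $h(c)$ be the sum of its shifts. For a vertex $v$, let $h(v)$ be the sum of the shifts across the strips around $v$. These sums and their partial sums are bounded by a constant $H$ independent of $D$, and we take $D$ much larger than $H$. Call $c$ \dfn{deep} if it meets only regular vertices and bands and has at least $D$ normally parallel components of $\partial G$ on each side. All but boundedly many components are deep.

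Near a deep component $c$ the dividing set is a spiral. Start on the core of a strip crossed by $c$, in the gap just above the rung of height $u$, where $|u|\leq D/4$. Run once around alongside $\gamma$, and return to the starting point along the core. The result is a simple closed curve $c_u$ isotopic to $c$ that meets $\gamma$ in exactly $|h(c)|$ consecutive marked points. In particular $h(c)$ is even. Changing $u$ by one is an isotopy through curves transverse to $\gamma$, and it permutes the intersection points cyclically.

Let $\gamma_T=\gamma\cap T$ and let $s$ be its slope.

\begin{lemma}\label{holonomy}
Let $c$ be a deep component and $v$ any vertex of $G$.
\begin{enumerate}
\item If $c$ is inessential, then $|h(c)|=2$.
\item If $c$ is essential and $s\neq r$, then the curves $c_u$ meet $\gamma_T$ minimally.
\item $|h(v)|\leq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $|h(c)|\geq4$ and $c_0$ forms a bigon with $\gamma$. Take an innermost one. After changing $u$, its corners are the middle two of four consecutive marked points $p_1,p_2,p_3,p_4$ of $c_u$, and $p_1,p_4$ are not on the bigon. The arcs $p_1p_2p_3$ and $p_2p_3p_4$ are then in mirror image configurations. One of them is trivial from the outside, contradicting $(*)$. So there are no bigons when $|h(c)|\geq4$.

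If $h(c)=0$, then $\gamma$ has several components parallel to $c$. This contradicts tightness in case (1), and contradicts $s\neq r$ in case (2). Item (1) follows, since an inessential curve that meets $\gamma$ forms a bigon with it. Item (2) follows too, since a curve of slope $r\neq s$ meets $\gamma_T$ at least twice.

For (3) we may assume $v$ is regular and $h(v)\neq0$. Following rungs once around $A_e$ gives an order preserving, partially defined map on the points of $\Gamma$ on one side. Its orbits are monotone, and by Lemma~\ref{rungs} each component of $\Gamma\cap A_e$ gives at most one orbit. Near $v$ the map is a translation by $|h(v)|$. So $|h(v)|$ consecutive points there lie on distinct components, none of them closed. But $\Gamma\cap A_e$ has only two arcs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thicken}]
We put the finitely many possible slopes $r$ in $\E(M)$. So we may assume that $s\neq r$ if there are essential components. Orient the components of $\gamma_T$ in parallel. If there are essential components, let $\mathbf r$ be the primitive class of slope $r$ with $m=\mathbf r\cdot[\gamma_T]>0$. By Lemma~\ref{holonomy}, every deep essential component has $|h(c)|=m$. Set
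\[
k=\sum_{c\text{ deep and essential}}\sign h(c).
\]

We first compute $[\gamma_T]$. The cores of the three strips of $T$ close up to curves isotopic to the three edges of $\partial X$. Up to $O(1)$, the intersection number of $\gamma_T$ with such a curve is the signed count of the rungs in the strip. Associate the $j$th rung with the component $c$ of $\partial G$ through the $j$th point of $S$. All but boundedly many rungs are associated with deep components.

If $c$ is a deep vertex link, then each $c_u$ is null-homologous and crosses two rungs, so the nearby rungs alternate in sign. The points of deep vertex links fill boundedly many intervals on each edge, so their total contribution is $O(1)$. If $c$ is deep and essential, then all crossings of $\gamma_T$ with $c_u$ have the same sign. So the nearby strands all run in the direction of $\mathbf r$ or all in the direction of $-\mathbf r$. Since $\mathbf r\cdot[\gamma_T]>0$, the direction is decided by the handedness of the spiral, which is the sign of $h(c)$. Thus
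\begin{equation}\label{class}
[\gamma_T]=\epsilon'k\,\mathbf r+O(1)
\end{equation}
for a universal sign $\epsilon'$. If there are no essential components this says that $[\gamma_T]$ is bounded, which leaves finitely many slopes. So assume there are some.

Next we bound $k$ on one side. Let $G'$ be the union of the components of $G$ that have an essential boundary curve. Suppose it has $n_0$ vertices, $n_1$ bands and $n_2$ inessential boundary curves. The inessential curves bound disks in $M$, and we cap them off. No component of the resulting surface is closed, and none is a disk because $T$ is incompressible. Hence
\[
n_0-n_1+n_2\leq0 .
\]
Each band has four corners, and the shifts of its two long steps cancel. Using Lemma~\ref{holonomy}(3) we get
\[
\sum_{c\subset\partial G'}\epsilon h(c)=2n_1+\sum_{v\in G'}\epsilon h(v)\geq2n_1-2n_0 .
\]
By Lemma~\ref{holonomy}(1) the inessential curves contribute at most $2n_2+O(1)$ to the left side. The essential ones contribute $\epsilon mk+O(1)$. Therefore
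\[
\epsilon mk\geq-2(n_0-n_1+n_2)-O(1)\geq-O(1),
\]
and $\epsilon k$ is bounded below.

Together with \eqref{class}, this shows that $s$ lies in the union of a fixed finite set and finitely many sequences, given by classes $\epsilon\epsilon'j\,\mathbf r+\mathbf v$ with $j\geq0$ and $\mathbf r\cdot\mathbf v>0$. All these sequences approach their limits from the same side. That side is determined by $\epsilon\epsilon'$, so it is the same for every $M$. We can therefore read it off from one example. The exteriors of the non-thickenable solid tori of the right handed trefoil force the slopes $1/j$ to occur \cite{EH05}, and these approach $0$ from the clockwise side. So the sequences are descending.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{attained}]
The exterior of a non-trivial knot has incompressible boundary. Given a solid torus representing $K$, identify its complement with a fixed exterior by an ambient isotopy and apply Theorem~\ref{thicken}. We see that it thickens to a solid torus with slope in $\E(K)$, and thickening does not lower the slope. The set $\E(K)\cap\Q$ contains no infinite increasing sequence. So among its elements that are slopes of solid tori there is a largest, and this is $\omega(K)$. A solid torus of that slope contains a standard neighborhood of a Legendrian knot with $\tb=\lfloor\omega(K)\rfloor$.
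\end{proof}

\begin{proof}[Proof of Corollaries~\ref{knotcor} and~\ref{framing}]
The same argument shows that the slopes of the thickenings of a given solid torus have a maximum, and that it lies in $\E(K)$. This is Corollary~\ref{knotcor}(1).

If $N$ has slope $s\notin\E(K)$, it thickens to some $N'$ of slope $s'>s$. Take a convex annulus from a ruling curve of slope $s'$ on $\partial N$ to a Legendrian divide on $\partial N'$. While $\partial N$ has more than two dividing curves, this annulus contains a bypass that reduces their number. This gives Corollary~\ref{knotcor}(2).

For Corollary~\ref{framing}, measure slopes using any longitude of $K$. A standard neighborhood of $K$ thickens to a tight solid torus with slope in $\E(K)\cap\Q$, and this set is bounded above.
\end{proof}

\section{Knots of prescribed width}\label{realsec}

We now prove Theorem~\ref{realize}. We first find a Legendrian unknot that keeps a given unknotted solid torus from thickening. We then tie its complement into a uniformly thick knot, which turns this property of a link into a property of a knot type.

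\begin{proposition}\label{block}
Let $N\subset(S^3,\xi_{std})$ be an unknotted solid torus with two dividing curves of slope $r\in(-2,0)$, and let $N^+$ be the union of $N$ and an invariant collar. There is a Legendrian knot $\eta\subset\Int N^+\setminus N$ with the following properties.
\begin{enumerate}
\item It is a Legendrian band sum of two $\tb=-1$ unknots that lie in disjoint Darboux balls in $N^+\setminus N$. In particular $\tb(\eta)=-1$, and $\eta$ has linking number zero with the core of $N$.
\item It bounds an embedded disk in $N^+$.
\item There is no tight contact structure on $S^3$ in which $\eta$ is Legendrian with $\tb=-1$ and $\partial N$ is convex with slope greater than $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $r=-a/b$ in lowest terms with $a,b>0$. Write the collar as $T^2\times[0,3]$, with $\partial N$ at level $0$. We may assume that every level contains a Legendrian divide. Let $V=S^3\setminus\Int N$ and let $\widetilde V$ be its $2a$-fold cyclic cover. A curve of slope $r$, traversed twice, lifts to a longitude of $\widetilde V$. Filling $\widetilde V$ along this longitude gives a $3$--sphere $\widetilde S$.

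\smallskip
\noindent
{\bf The initial arc.} Write $T^2=S^1_\mu\times S^1_\lambda$ and choose short arcs $I'\subset S^1_\mu$ and $I\subset S^1_\lambda$. Take $\tb=-1$ unknots $O_1,O_2$, bounding disks $\Delta_1,\Delta_2$ in disjoint Darboux balls in $I'\times I\times(0,1)$. Join $O_1$ to $O_2$ by an arc in $I'\times I\times(0,2)$ that crosses $\Int\Delta_1$ once, misses $\Int\Delta_2$, and somewhere rises above level $1$.

Near the beginning of this arc perform two finger moves across $N$, staying over $I$ and below level $1$. The first finger passes through $\Delta_2$ on its way, and the second misses both disks. We choose them so that the new arc $\delta$ does the following, in order:
\begin{itemize}
\item it crosses $\Delta_2$, goes once around $S^1_\mu$, and crosses back through $\Delta_2$;
\item it goes once around $S^1_\mu$ in the opposite direction;
\item it crosses $\Delta_1$ and ends on $O_2$.
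\end{itemize}
The finger moves are isotopies in $N^+\setminus(O_1\cup O_2)$. So $O_2$ still bounds a disk $\Delta_2'\subset N\cup(T^2\times[0,1))$ whose interior misses $O_1\cup\delta$. Make $\delta$ Legendrian by a $C^0$-small isotopy.

Fix a lift $\widetilde O_1\cup\widetilde\delta\cup\widetilde O_2$ to $\widetilde V$. The second crossing with $\Delta_2$ takes place on another sheet. So $\widetilde\delta$ crosses the lifted disk $\widetilde\Delta_2$ once and then $\widetilde\Delta_1$ once. The lift extends only slightly more than one sheet in the direction of $S^1_\mu$, so it lies in $Q\times(0,2)$ for a rectangle $Q\subset\partial\widetilde V$.

\smallskip
\noindent
{\bf The knots $\eta_k$.} Given $k\geq0$, take Legendrian divides $C_1,\ldots,C_k$ at different levels in $(2,3)$. Identify a small neighborhood of $C_i$ with a neighborhood of the zero section in $J^1S^1$. In it let $C_i'$ be the Legendrian knot whose front winds twice, with one crossing and no cusps. A lift $\widetilde C_i'$ is the $1$--jet of a function on a component of the preimage of $C_i$, so it is Legendrian isotopic to that component.

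Hence the $\widetilde C_i'$ bound disjoint disks $E_i$ in $\widetilde S$, and their contact framings agree with the disk framings. Each $E_i$ is a meridian disk of the filling torus together with an annulus. Between levels $0$ and $2$ we take these annuli to be vertical, over curves that avoid $Q$. So the disks miss $\widetilde O_1\cup\widetilde\delta\cup\widetilde O_2$. They do not separate the region between levels $1$ and $3$, since one can pass around their boundaries.

In that region join $\widetilde\delta$ to each $\widetilde C_i'$ by an arc whose interior misses all the $E_j$. After a small perturbation these arcs project to disjoint embedded Legendrian arcs that meet $\delta$ and the $C_j'$ only at their ends. Let $\delta_k$ be the Legendrian band sum of $\delta$ with $C_1',\ldots,C_k'$ along them. Let $\eta_k$ be the Legendrian band sum of $O_1$ and $O_2$ along $\delta_k$.

Item (1) holds for $\eta_k$ by construction. The interior of $\Delta_2'$ misses $O_1\cup\delta_k$, so in $N^+$ we can shrink $O_2$ across $\Delta_2'$ and retract the band. This gives Item (2).

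\smallskip
\noindent
{\bf The lifted knot.} The lift $\widetilde\eta_k\subset\widetilde S$ is the band sum of the unlink $\widetilde O_1\cup\widetilde O_2$ along the lift of $\delta_k$. By Section~\ref{bands} its contact framing is $-1$. In other words, the framing $-1$ of $\eta_k$ lifts to the framing $-1$ of $\widetilde\eta_k$.

Sliding across the disks $E_i$ takes the lift of $\delta_k$ back to $\widetilde\delta$. Each $\widetilde C_i'$ has contact framing $0$, so each band sum has raised the framing of the arc by one. Therefore $\widetilde\eta_k$ is obtained from $\widetilde\eta_0$ by putting $k$ right handed full twists in the band. The edges of the band are oppositely oriented, so these twists consist of negative crossings. The oriented resolution of one of them is the two component unlink, whose polynomial is $(v^{-1}-v)/z$. The skein relation gives
\begin{equation}\label{skein}
P(\widetilde\eta_k)-1=v^{-2k}\bigl(P(\widetilde\eta_0)-1\bigr).
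\end{equation}

The knot $\widetilde\eta_0$ has a non-trivial Fox $3$--coloring. Color $\widetilde O_1$ by $0$ and $\widetilde O_2$ by $1$, and give the two edges of the band equal colors, so that passing under the band changes nothing. The band starts with color $0$. It has color $2$ after crossing $\widetilde\Delta_2$, and color $1$ after crossing $\widetilde\Delta_1$, as required. So the determinant of $\widetilde\eta_0$ is divisible by $3$, and $P(\widetilde\eta_0)\neq1$. By \eqref{mfw} and \eqref{skein} we can fix $k$ so large that
\begin{equation}\label{small}
\tbb(\widetilde\eta_k)<-1 .
\end{equation}
Set $\eta=\eta_k$.

\smallskip
\noindent
{\bf The obstruction.} Suppose there is a tight contact structure as in Item (3). Shrink $N$ to a solid torus with two dividing curves of slope $r'\in(r,0)$, and let $V'\supset V$ be its complement. With its own meridian and longitude, $V'$ has slope $1/r'<-b/a$. Shrinking $N$ further, to slope $-2$, shows that $V'$ thickens to slope $-1/2$. By Section~\ref{tori}, $V'$ is universally tight and embeds in the region $\{\rho^2<a/b\}$ with contact form $d\phi+\rho^2d\theta$.

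On the $2a$-fold cover of this region put $\phi=2a\phi'$ and $\theta=\theta'-2b\phi'$. The form becomes
\[
2(a-b\rho^2)\,d\phi'+\rho^2\,d\theta' .
\]
This is the standard form $|z_1|^2d\arg z_1+|z_2|^2d\arg z_2$ on the ellipsoid $|z_1|^2+2b|z_2|^2=2a$ with the circle $z_1=0$ removed. The meridians of that circle are the curves on which $\rho$ and $\theta'$ are constant, and these are the lifts of the curves of slope $r$. So the lifted contact structure on $\widetilde V$ extends to the tight contact structure on $\widetilde S$. In it $\widetilde\eta_k$ is Legendrian with $\tb=-1$, which contradicts \eqref{small}.
\end{proof}

The next lemma is the usual way that uniform thickness is applied to satellites \cite{EH05,EV}.

\begin{lemma}\label{pullback}
Let $U\subset(S^3,\xi_{std})$ be an unknotted solid torus with two dividing curves of slope $-1$. Let $\psi$ be a contactomorphism from $U$ to a standard neighborhood of a maximal $\tb$ representative of a uniformly thick knot. For every tight contact structure $\xi$ on $S^3$ and compact set $A\subset\Int U$, there is a tight contact structure on $S^3$ that equals $\psi^*\xi$ near $A$ and $\xi_{std}$ outside $U$.
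\end{lemma}
\begin{proof}
In $\xi$, the solid torus $\psi(U)$ thickens to a standard neighborhood of a maximal $\tb$ representative. After an isotopy of $\xi$ supported away from $\psi(A)$, this neighborhood is $\psi(U)$, with the same boundary foliation as for $\xi_{std}$. Then $\psi^*\xi$ is isotopic to $\xi_{std}|_U$ relative to $\partial U$, so its extension by $\xi_{std}$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realize}]
Integers are widths by Lemma~\ref{utp}. Write any other rational number as $x=r+n+1$, with $r\in(-2,-1)$ and $n$ an integer. Let $U_1$ be a standard neighborhood of the $\tb=-1$ unknot. Take concentric solid tori $N\subset N^+\subset\Int U_1$ of slope $r$, and let $\eta$ be given by Proposition~\ref{block}.

Let $\psi_1$ be a contactomorphism from $U_1$ to a standard neighborhood of a maximal representative of a uniformly thick knot with $\tbb=n$. It adds $n+1$ to slopes on $\partial N$. The knot $\psi_1(\eta)$ is still an unknot with $\tb=-1$ that has linking number zero with $\psi_1(N)$. Let $U_2$ be the complement of a small standard neighborhood of $\psi_1(\eta)$. Let $\psi_2$ be a contactomorphism from $U_2$ to a standard neighborhood of a left handed trefoil $L_2$ with maximal $\tb$. The core of $\psi_1(N)$ is null-homologous in $U_2$, so $\psi_2$ preserves slopes on its boundary.

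Let $K$ be the knot type of the core of $\psi_2\psi_1(N)$. This solid torus has slope $x$, so $\omega(K)\geq x$. If $\omega(K)>x$, there is a tight contact structure on $S^3$ in which $\psi_2\psi_1(N)$ has convex boundary of slope greater than $x$. Apply Lemma~\ref{pullback} to $\psi_2$ with $A=\psi_1(N)$. This gives a tight structure in which $\psi_1(N)$ has slope greater than $x$ and $\psi_1(\eta)$ is Legendrian with $\tb=-1$. Now apply the lemma to $\psi_1$ with $A=N\cup\eta$. This gives a tight structure in which $N$ has slope greater than $r$ and $\eta$ is Legendrian with $\tb=-1$, contrary to Proposition~\ref{block}. So $\omega(K)=x$.

We turn to Lagrangian slice knots. A non-trivial one has $\tbb=-1$, so its width lies in $\Q\cap[-1,0)$ by Theorem~\ref{attained}. Given a rational $r\in[-1,0)$, take an unknotted $N$ of slope $r$ and repeat the construction without $\psi_1$. We obtain a knot $K$ of width $r$, necessarily non-trivial. It is represented by $\psi_2(L)$, where $L$ is a Legendrian core of $N$ with $\tb=-1$.

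The link $L\cup\eta$ is obtained by one Legendrian band sum from the standard unlink $L\cup O_1\cup O_2$. So $L$ and $\eta$ bound disjoint Lagrangian disks in $B^4$. By Theorem~\ref{cet}, contact $(+1)$-surgery on $L\cup\eta$ has a strong filling $Z$. Let $\eta^*\subset\partial Z$ be the Legendrian knot dual to $\eta$. Its meridian is the meridian of $U_2$.

Attach a round symplectic $1$--handle \cite{Avdek} to $Z\sqcup B^4$ along $\eta^*$ and $L_2$. On the boundary, this removes standard neighborhoods of the two knots and glues the resulting tori, matching their meridians and their dividing curves. With a suitable orientation of $L_2$, the new boundary is contact $(+1)$-surgery on $\psi_2(L)$. This surgery is therefore strongly fillable, and $K$ is Lagrangian slice by Theorem~\ref{cet}.
\end{proof}

\section{Cables}\label{cablesec}

To prove Theorem~\ref{cables} we use three known results. In the first two, $p\geq2$ and $m>0$.
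\begin{enumerate}
\item[(A)] The knot type $K_{(p,q)}$ has a representative with $\tb=pq+m$ if some solid torus representing $K$ has a boundary collar that is a continued fraction block with $m$ positive and $m$ negative basic slices and center slope $q/p$ \cite[Section~1.3]{CEM}.
\item[(B)] If $\tbb(K_{(p,q)})=pq+m$, then $K$ is Lagrangian slice, $q=-1$ and $\omega(K)\geq-1/(p+m)$ \cite[Theorem~1.4]{ELiT}. Moreover $m\leq p-1$ \cite[Section~1.3]{CEM}.
\item[(C)] Contact $(+1)$-surgery on a Legendrian representative $L$ of $K$ has non-zero Ozsv\'ath--Szab\'o contact invariant if $\tb(L)-\rot(L)=2\tau(K)-1$, $\tb(L)+1\geq2\tau(K)$ and $\tau(K)=\nu(K)$ \cite{Golla}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{cables}]
By Theorem~\ref{attained}, the slopes of solid tori representing $K$ are exactly the rational numbers $s\leq\omega(K)$. A Legendrian $(p,q)$-cable with $\tb\leq pq$ lies on the convex boundary of one of these, and then $\tb\leq pq-|s\bullet q/p|$. Equality holds for a ruling curve or Legendrian divide on a torus with two dividing curves. If $q/p>\omega(K)$, this excludes $\tb=pq$, and by stabilizing it also excludes $\tb>pq$. Item (1) follows.

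Suppose $q/p\leq\omega(K)$. Then $\tbb(K_{(p,q)})\geq pq$, and by (B) equality holds unless $K$ is smoothly slice and $q=-1$. Assume we are in that case. The slice-Bennequin inequality \cite{Rudolph} gives $\tbb(K)\leq-1$, so $\omega(K)<0$ by Theorem~\ref{attained}. Put
\[
d=\lfloor-1/\omega(K)\rfloor\geq p,\qquad m=\min\{p-1,\,d-p\}.
\]
By (B) we have $\tbb(K_{(p,-1)})\leq-p+m=\min\{-1,d-2p\}$. It remains to realize this value when $m>0$.

Take a solid torus $N$ representing $K$ with two dividing curves of slope $-1/(p+m)$. It has a Legendrian core $L$ with $\tb(L)=-1$. Since $K$ is slice, $\rot(L)=0$ and $\tau(K)=\nu(K)=0$. By (C), contact $(+1)$-surgery on $L$ has non-zero contact invariant, and so is tight. The surgery replaces $N$ by a solid torus with meridian of slope $0$. Its dividing curves are longitudinal, so it is a standard neighborhood of a Legendrian knot $\Lambda$.

Stabilize $\Lambda$ inside this neighborhood $p+m-1$ times, with $m$ stabilizations of each sign among the first $2m$. This is possible because $m\leq p-1$. The successive standard neighborhoods have slopes $-1/(p+m),\ldots,-1/2,-1$. Legendrian surgery on the stabilized knot restores the meridian $\infty$. So it produces $S^3$, and turns the neighborhood of $\Lambda$ into a solid torus representing $K$. Legendrian surgery preserves non-vanishing of the contact invariant \cite{OS}, so the contact structure is $\xi_{std}$. The first $2m$ stabilizations give a collar as in (A), with center slope $-1/p$. Hence $K_{(p,-1)}$ has a representative with $\tb=-p+m$.
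\end{proof}

\end{document}
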